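\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\msh}{\mu\mathrm{sh}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\rot}{rot}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\begin{document}

\title{Existence of augmentations in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(\Lambda\) be a closed connected stably framed manifold of dimension \(n\geq3\). We show that a local system on \(\Lambda\) is the microlocal monodromy of a compactly supported sheaf, for some Legendrian embedding in \(\R^{2n+1}\) compatible with the framing, if and only if a class in the algebraic \(K\)-group \(K_n\) vanishes. This decides which regular homotopy classes with stably trivial Gauss map contain a Legendrian with non-empty augmentation category. We deduce that the rotation numbers of Legendrian \(3\)-spheres with an augmentation over \(\F_2\) are exactly the multiples of \(3\), and that augmentations in higher dimensions need not come from immersed Lagrangian fillings.
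\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{NRSSZ}, Ng-Rutherford-Shende-Sivek-Zaslow organised the augmentations of a Legendrian link in \(\R^3\) into a unital \(A_\infty\)-category \(\mathcal{A}ug_+\). In \cite{Liu}, Liu defined this category in all dimensions, in characteristic 2. The first question about it is when it has an object.

For knots, an augmentation has strong topological consequences. An evenly graded augmentation forces the rotation number to vanish \cite{Sab}, and it sends the class of the knot to \(-1\) \cite{Lev}. Over \(\F_2\), it is induced by an orientable immersed Lagrangian filling \cite{PR}. In higher dimensions one has the duality sequence of \cite{EES}, but we know of no earlier result by which an augmentation restricts the regular homotopy class of a simply connected Legendrian. We show that there is such a restriction, that it lies in algebraic \(K\)-theory, and that it is the only one when the Gauss map is stably trivial.

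Let \(R\) be a field or \(\Z\). Let \(\Lambda\) be a closed stably framed \(n\)-manifold, and let \(\cL\) be a local system of free \(R\)-modules of finite positive rank on \(\Lambda\). The local system has a class in the cohomology of \(\Lambda\) with coefficients in the spectrum \(K(R)\). Evaluating on the framed fundamental class gives
\[\langle\cL,[\Lambda]\rangle\in K_n(R).\]
If \(\cL\) is trivial of rank one, this is the image of \([\Lambda]\) under the unit map \(\pi_n^s\to K_n(R)\).

A \emph{framing} of a Legendrian in \(\R^{2n+1}=J^1\R^n\) is a null-homotopy of its stable Gauss map to \(U/O\). It induces a stable framing of the underlying manifold, and every stable framing arises in this way from a unique regular homotopy class. It also assigns a local system, the \emph{microlocal monodromy}, to each sheaf on \(\R^{n+1}\) microsupported on the Legendrian. Our main result is the following.

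\begin{thm}\label{main}
Let \(\Lambda\) be connected and \(n\geq3\). The following are equivalent.
\begin{enumerate}
\item There are a framed Legendrian embedding \(\Lambda\subset\R^{2n+1}\) inducing the given stable framing, and a compactly supported sheaf microsupported on it with microlocal monodromy \(\cL\).
\item \(\langle\cL,[\Lambda]\rangle=0\) in \(K_n(R)\).
\end{enumerate}
The implication from \textup{(1)} to \textup{(2)} holds for all \(n\geq1\).
\end{thm}

Over a field, a graded augmentation exists exactly when a compactly supported sheaf of microlocal rank one does, by \cite{GPS,EL,AE} (see Section \ref{augs}). So the regular homotopy class of \(\Lambda\) contains a Legendrian with an augmentation if and only if (2) holds for some \(\cL\) of rank one. For \(n=1\), condition (2) is an equation in \(K_1(R)=R^\times\), and it is the sheaf version of the result of \cite{Lev}.

A Legendrian \(S^{4k-1}\subset\R^{8k-1}\) is determined up to regular homotopy by its rotation number \(\rot\in\pi_{4k-1}(U)=\Z\). Let \(m_k=24,240,504,480,\dots\) be the denominator of \(B_{2k}/4k\), where \(B_{2k}\) is the Bernoulli number. Let \(m_k(p)\) be its largest divisor prime to \(p\), with \(m_k(0)=m_k\). Let \(a_k=2\) for \(k\) odd and \(a_k=1\) for \(k\) even.

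\begin{thm}\label{spheres}
\leavevmode
\begin{enumerate}
\item If a Legendrian \(S^{4k-1}\subset\R^{8k-1}\) has an augmentation over a field of characteristic \(p\geq0\), then \(m_k(p)\) divides its rotation number.
\item Over \(\C\), and over \(\F_p\) for \(p\) odd, every multiple of \(m_k(p)\) occurs. Over \(\F_2\), every multiple of \(a_km_k(2)\) occurs, and for \(k=1\) every multiple of \(3\) occurs.
\item The rotation numbers of spheres with a compactly supported sheaf of microlocal rank one over \(\Z\) are exactly the multiples of \(a_km_k\).
\end{enumerate}
\end{thm}

For \(k=1\), a count of holomorphic disks modulo \(2\) thus imposes a congruence modulo \(3\), and over \(\Z\) the modulus is \(48\). These are the congruences that the signature theorem and Rokhlin's theorem would give if the sphere had an oriented or a spin filling. However, fillings need not exist.

\begin{thm}\label{nofilling}
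There is a Legendrian homotopy sphere in \(\R^{21}\) which has an augmentation over every field, but bounds no orientable immersed Lagrangian.
\end{thm}

Roughly, a sheaf is a family of filtered complexes over \(\R^n\), whose graded pieces are the sheets of the front. Since \(K\)-theory does not distinguish a filtered complex from the sum of its graded pieces, the sheets of a family of acyclic complexes add up to zero. This gives one implication of Theorem \ref{main}. For the other, we show that elementary matrices act trivially on a bordism theory of fronts with sheaves, so that this theory is insensitive to Quillen's plus construction.

Several ideas come from earlier work. The class of Section \ref{construction} is in the spirit of Beilinson's \(K\)-theoretic index formula \cite{Bei}. For sheaves given by generating families on bundles of closed manifolds, Theorem \ref{index} is a form of the index theorem of Dwyer-Weiss-Williams \cite{DWW}. The closest precedent for Section \ref{realisation} is Igusa and Klein's description of the fibre of \(Q(BG_+)\to\Omega^\infty K(R)\) by filtered acyclic complexes \cite{IK,Igu}, although we do not use it. Secondary \(K\)-theoretic invariants of generating families appear in \cite{EG,AI}. Abouzaid-Kragh \cite{AK} used the \(J\)-homomorphism and Floer homotopy theory to restrict the immersion classes of nearby Lagrangians.

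We do not treat general non-trivial Gauss maps, and in particular we say nothing about spheres of dimension \(4k+1\) with non-zero rotation number. All proofs are carried out for sheaves. The comparison with holomorphic curves is quoted, and it is used only to restate the results for augmentations.

The paper is organised as follows. Section \ref{background} collects the results that we quote. In Section \ref{construction}, we construct the obstruction and compute it. In Section \ref{realisation}, we construct a sheaf when the obstruction vanishes. In Section \ref{applications}, we prove Theorems \ref{spheres} and \ref{nofilling}.

\section{Background}\label{background}

\subsection{Framed Legendrians}

Let \(B\) be a manifold with the homotopy type of a finite complex. A \emph{Legendrian over \(B\)} is an embedded Legendrian \(\Lambda\subset J^1B=T^*B\times\R_z\) whose base projection \(p:\Lambda\to B\) is proper. We write \(\pi:\Lambda\to B\times\R\) for the front projection.

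There is a tautological isomorphism \(T\Lambda\otimes\C\cong p^*TB\otimes\C\). A \emph{framing} is a stable isomorphism \(T\Lambda\cong p^*TB\), with a homotopy from its complexification to the tautological one. This is the same as a null-homotopy of the stable Gauss map. If \(p\) is a covering, then \(dp\) is a framing.

If \(g:B'\to B\) is transverse to \(p\), then \(B'\times_B\Lambda\) is an immersed Legendrian in \(J^1B'\), and it inherits any framing. When it is embedded, we call it the \emph{pullback} of \(\Lambda\). Pullbacks along submersions always exist. A \emph{concordance} is a Legendrian over \(B\times\R\) which is pulled back from \(B\) over each of \(B\times(-\infty,0]\) and \(B\times[1,\infty)\). Its two ends need not be diffeomorphic.

Fix a discrete group \(G\), and put \(h(B)=[B,Q(BG_+)]\), where \(Q=\Omega^\infty\Sigma^\infty\). By the Pontryagin-Thom construction, \(h(B)\) is the bordism group of proper maps \(p:\Lambda\to B\) with a stable isomorphism \(T\Lambda\cong p^*TB\) and a principal \(G\)-bundle on \(\Lambda\). So a framed Legendrian with a \(G\)-bundle has a class \([\Lambda]\in h(B)\).

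\begin{lem}\label{hprinciple}
Every class in \(h(B)\) is represented by a framed Legendrian with a \(G\)-bundle whose base projection is finite-to-one. Any two such representatives are joined by a concordance of the same kind.
\end{lem}

\begin{proof}
Complexifying the stable isomorphism gives a formal Legendrian immersion, because \(U/U(d)\) is \(2d\)-connected. Gromov's \(h\)-principle, which is relative and \(C^0\)-dense \cite[Chapter 16]{EM}, deforms it to a Legendrian immersion that is still proper over the base. The deformation provides a framing. A generic Legendrian immersion is embedded. It is also finite-to-one over the base, since germs of functions with a non-isolated critical point have infinite codimension. For the second claim, apply the same argument to a bordism, relative to its ends.
\end{proof}

\subsection{Sheaves and microsheaves}

We use the derived \(\infty\)-category of sheaves of \(R\)-modules, and refer to \cite{KS,Gui} for microsupport. We embed \(J^1B\) in the cosphere bundle of \(B\times\R\) so that \(R_{\{z\geq f\}}\) is microsupported on the \(1\)-jet of \(f\).

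For \(\Omega\subset B\times\R\) open, let \(\Sh_\Lambda(\Omega)\) be the category of sheaves on \(\Omega\) with perfect stalks and with microsupport at infinity in \(\Lambda\). We call an object \(F\) of \(\Sh_\Lambda(B\times\R)\) a \emph{sheaf along \(\Lambda\)}. Above and below the front, it is pulled back from locally constant complexes \(F_+\) and \(F_-\) on \(B\). Let \(\msh_\Lambda\) be the Kashiwara-Schapira stack of microsheaves on \(\Lambda\) with perfect microstalks, and let \(\mu:\Sh_\Lambda\to\pi_*\msh_\Lambda\) be microlocalisation.

\begin{thm}\label{facts}
\leavevmode
\begin{enumerate}
\item \textup{(\cite[Part 10]{Gui}, \cite{Jin})} The stack \(\msh_\Lambda\) is locally constant with stalk \(\mathrm{Perf}(R)\). A framing identifies it with the stack of locally constant perfect complexes on \(\Lambda\). The identification commutes with pullbacks, and takes \(\mu(R_{\{z\geq f\}})\) to \(R\). In characteristic \(2\), a global object of rank one exists whenever the Maslov class vanishes.
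\item \textup{(\cite[Part 10]{Gui}, \cite{JT,NS})} If \(p\) is finite-to-one, then at each \(x\in B\times\R\) the functor \(\mu\) identifies the stalk \((\pi_*\msh_\Lambda)_x\) with the quotient of \((\Sh_\Lambda)_x\) by the constant sheaves.
\item \textup{(\cite{GKS})} A sheaf along \(\Lambda\) extends uniquely to a sheaf along the concordance traced out by a compactly supported Legendrian isotopy.
\item \textup{(\cite{Li})} Let \(L\) be an embedded exact Lagrangian cobordism in the symplectisation of \(J^1\R^n\), with negative end \(\Lambda_0\) and positive end \(\Lambda_1\). Let \(F\) be a compactly supported sheaf along \(\Lambda_0\), and suppose that \(\mu(F)\) extends to a microsheaf \(\mathcal M\) on the Legendrian lift of \(L\). Then \(\mathcal M|_{\Lambda_1}\) is the microlocalisation of a compactly supported sheaf along \(\Lambda_1\).
\end{enumerate}
\end{thm}

The \emph{microlocal monodromy} of \(F\) is the image of \(\mu(F)\) under the identification in (1).

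\begin{lem}\label{hom}
Let \(F,F'\) be sheaves along Legendrians over \(B\), with \(F'_-=0\). Suppose that the front of \(F\) lies in \(\{z<a\}\) and the front of \(F'\) lies in \(\{z>a\}\). Then \(\Hom(F,F')\simeq\Hom(F_+,F'_+)\).
\end{lem}

\begin{proof}
The support of \(F'\) lies in \(\{z>a\}\), so we may restrict to this set. There \(F=q^*F_+\), where \(q\) is the projection to \(B\). Hence the left side is \(\Hom(F_+,q_*F')\). By the microlocal Morse lemma, \(q_*F'\simeq F'_+\).
\end{proof}

\subsection{Augmentations}\label{augs}

Let \(R\) be a field. Let \(\Lambda\subset\R^{2n+1}\) be a closed connected Legendrian with vanishing Maslov class, which is spin unless \(R\) has characteristic 2. Augmentations are always \(\Z\)-graded.

By \cite[Theorem 1.1 and Section 6.4]{GPS}, compactly supported sheaves microsupported on \(\Lambda\) are equivalent to modules over the wrapped Floer algebra of a linking disk, and the microstalk is the underlying complex of the module. By the surgery formula \cite{EL,AE}, this algebra is quasi-isomorphic to the Chekanov-Eliashberg algebra with coefficients in chains on the based loop space of \(\Lambda\). A module of rank one is given by an augmentation, and for degree reasons an augmentation factors through the algebra with coefficients in \(R[\pi_1\Lambda]\). Therefore \(\Lambda\) has an augmentation if and only if there is a compactly supported sheaf of microlocal rank one along \(\Lambda\). We use nothing about morphisms in \(\mathcal{A}ug_+\).

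\subsection{\(K\)-theory and the plus construction}\label{plus}

See \cite[Chapter IV]{Wei} for the following. Fix a representation \(\rho:G\to GL_r(R)\), with \(r\geq1\). A \(G\)-bundle on \(\Lambda\) then has an associated local system \(\cL\). The representation gives a map of spectra \(\Sigma^\infty BG_+\to K(R)\), and so a natural homomorphism
\[u:h(B)\to K(R)^0(B).\]
If \(p:\Lambda\to B\) is a finite covering, then \(u[\Lambda]=[p_*\cL]\). A closed framed Legendrian over \(\R^n\subset S^n\) has its class in \(\pi_n^s(BG_+)\subset h(S^n)\), and then \(u[\Lambda]=\langle\cL,[\Lambda]\rangle\).

Let \(Z\) be a finite acyclic complex whose fundamental group surjects onto \(A_5\), such as a spine of the Poincar\'e sphere. For a group \(\Gamma\) containing \(A_5\), let \(B\Gamma^+\) be the mapping cone of \(Z\to B\Gamma\). The map \(B\Gamma\to B\Gamma^+\) has acyclic homotopy fibre. We apply this, for \(N\geq5\), to the wreath product \(\Gamma_N=G\wr\Sigma_N\), and to \(GL_{Nr}(R)\), to which \(\Gamma_N\) maps by block monomial matrices. By the Barratt-Priddy-Quillen-Segal theorem \cite{Seg}, the colimit over \(N\) of
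\[B\Gamma_N^+\to BGL_{Nr}(R)^+\]
is the map of base components \(Q_0(BG_+)\to\Omega_0^\infty K(R)\) that induces \(u\). The map \(B\Gamma_N\to Q_0(BG_+)\) classifies the tautological \(N\)-fold covering minus the trivial one.

\section{Construction and invariance of the obstruction class}\label{construction}

We first attach a \(K\)-theory class to any microsheaf. Microsheaves, unlike sheaves, extend over framed concordances, and this will allow us to compute the class.

\subsection{An auxiliary class}

Let \(\Lambda\) be a Legendrian over \(B\) with \(p\) finite-to-one. For \(\Omega\subset B\times\R\) open, consider the functors
\[\mathrm{Loc}(\Omega)\to\Sh_\Lambda(\Omega)\to\msh_\Lambda(\pi^{-1}\Omega),\]
where \(\mathrm{Loc}\) denotes locally constant perfect complexes. Their composite is zero. Applying \(K\)-theory and sheafifying gives a sequence of sheaves of spectra
\begin{equation}\label{sequence}
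\underline{K(R)}\to\cK\to\cK^\mu,
\end{equation}
whose first term is the constant sheaf.

\begin{lem}
The sequence \eqref{sequence} is a cofibre sequence.
\end{lem}

\begin{proof}
On a manifold this can be checked on stalks, and \(K\)-theory commutes with filtered colimits. The inclusion \(\mathrm{Perf}(R)\to(\Sh_\Lambda)_x\) of the constant sheaves is fully faithful, with right adjoint \(F\mapsto F_x\). So it is one half of a semi-orthogonal decomposition. By Theorem \ref{facts}(2), \(\mu\) identifies the other half with \((\pi_*\msh_\Lambda)_x\). The claim follows from the additivity theorem.
\end{proof}

Write \(I=[-\infty,\infty]\). Off the front we have \(\cK=\underline{K(R)}\) and \(\cK^\mu=0\). Since the front is proper over \(B\), the sequence extends to \(B\times I\), with \(\cK^\mu\) vanishing near \(B\times\partial I\).

\begin{defn}
A microsheaf \(\mathcal M\in\msh_\Lambda(\Lambda)\) gives a section of \(\cK^\mu\) over the pair \((B\times I,B\times\partial I)\). Its image under the connecting map of \eqref{sequence} is denoted
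\[\kappa(\Lambda,\mathcal M)\in K(R)^1(B\times I,B\times\partial I)\cong K(R)^0(B).\]
\end{defn}

\begin{lem}\label{properties}
With a suitable choice of sign in the last isomorphism:
\begin{enumerate}
\item \(\kappa\) is additive under disjoint union, and commutes with pullback along submersions;
\item the two ends of a finite-to-one concordance with a microsheaf have the same \(\kappa\);
\item if \(F\) is a sheaf along \(\Lambda\), then \(\kappa(\Lambda,\mu F)=[F_+]-[F_-]\).
\end{enumerate}
\end{lem}

\begin{proof}
The sequence \eqref{sequence} is natural under submersions and under enlarging \(\Lambda\). This gives (1). For (2), restrict the class of the concordance in \(K(R)^0(B\times\R)\) to the two ends.

For (3), the section \([\mu F]\) lifts to the section \([F]\) of \(\cK\) over \(B\times I\). The restriction of this lift to \(B\times\partial I\) is the section \(([F_-],[F_+])\) of \(\underline{K(R)}\). Hence, up to a universal sign, \(\kappa\) is the image of \(([F_-],[F_+])\) under the coboundary map of the pair. That map takes the difference of the two entries.
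\end{proof}

\subsection{The index formula}

\begin{thm}\label{index}
Let \(\Lambda\) be a framed Legendrian over \(B\), with \(p\) finite-to-one. Let \(\cL\) be the local system associated with a \(G\)-bundle on \(\Lambda\). Then \(\kappa(\Lambda,\cL)=u[\Lambda]\). In particular, if \(\cL\) is the microlocal monodromy of a sheaf \(F\), then
\[u[\Lambda]=[F_+]-[F_-]\in K(R)^0(B).\]
\end{thm}

\begin{proof}
By Lemmas \ref{hprinciple} and \ref{properties} and Theorem \ref{facts}(1), \(\kappa\) defines a homomorphism \(h(B)\to K(R)^0(B)\) that is natural under submersions. Every smooth map \(B'\to B\) extends to a submersion \(B'\times\R^m\to B\), and every finite complex is homotopy equivalent to a manifold. So \(\delta=\kappa-u\) is a natural homomorphism on the homotopy category of finite complexes. We must show that \(\delta=0\).

First let \(p:\Lambda\to B\) be a finite covering. For a generic function \(f\) on \(\Lambda\), the \(1\)-jet of \(f\) embeds \(\Lambda\) in \(J^1B\). The sheaf
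\begin{equation}\label{cover}
F=(p\times\mathrm{id})_*\bigl(\cL\otimes R_{\{z\geq f\}}\bigr)
\end{equation}
has microlocal monodromy \(\cL\), with \(F_-=0\) and \(F_+=p_*\cL\). By Lemma \ref{properties}(3), \(\delta[\Lambda]=0\).

Now let \(x\in h(B)\), with \(B\) a connected finite complex. After subtracting a multiple of the trivial covering, \(x\) maps to \(Q_0(BG_+)\). By compactness, it factors through \(Y^+\), the mapping cone of \(Z\to Y\), for some finite subcomplex \(Y\) of some \(B\Gamma_N\). Let \(y\in h(Y^+)\) be the tautological class. Its restriction to \(Y\) is a difference of coverings, so \(\delta(y)\) restricts to zero on \(Y\). The inclusion \(Y\to Y^+\) is a homology equivalence, so it induces an isomorphism on \(K(R)^0\). Hence \(\delta(y)=0\), and so \(\delta(x)=0\).
\end{proof}

\begin{proof}[Proof that \textup{(1)} implies \textup{(2)} in Theorem \ref{main}]
Take \(G=\pi_1\Lambda\), with \(\rho\) the monodromy of \(\cL\). By Theorem \ref{facts}(3), we may perturb \(\Lambda\) so that \(p\) is finite-to-one. Regard \(\Lambda\) as a Legendrian over \(S^n\), and extend the sheaf by zero. Then \(F_+=F_-=0\), so \(\langle\cL,[\Lambda]\rangle=u[\Lambda]=0\).
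\end{proof}

\section{Realisation by sheaves}\label{realisation}

We prove the converse in two stages. We first find a sheaf along some Legendrian in the correct framed bordism class. We then correct the Legendrian by surgery.

\subsection{Presentations}

\begin{defn}
Let \(E\) be a locally constant complex on \(B\). A \emph{presentation} of \(E\) consists of:
\begin{enumerate}
\item a framed Legendrian \(\Lambda_F\) over \(B\) with a \(G\)-bundle;
\item a sheaf \(F\) along \(\Lambda_F\) with \(F_-=0\);
\item an isomorphism of the microlocal monodromy of \(F\) with the associated local system \(\cL\);
\item an isomorphism \(F_+\simeq E\).
\end{enumerate}
We denote it by \(F\), and call it \emph{acyclic} if \(E=0\). We write \(F\sim F'\) if two presentations of \(E\) are the ends of a concordance carrying a presentation of the pullback of \(E\).
\end{defn}

For the rest of this subsection the base is a closed manifold \(M\). We use three elementary constructions.

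\emph{Horizontal sheets.} The sheaf \(R^r_{\{z\geq c\}}[-d]\), with the trivial \(G\)-bundle and the appropriate constant framing of \(\{z=c\}\), is a presentation of \(R^r[-d]\). Its class in \(h(M)\) is \((-1)^d\).

\emph{Cusps.} Over \(M\times\R_t\), take the constant sheaf with stalk \(R^r\) on
\[\{t>0,\ -t^{3/2}\leq z<t^{3/2}\}.\]
After reparametrising \(t\), this is a concordance from the empty presentation to the presentation \(\fib(R^r_{\{z\geq-1\}}\to R^r_{\{z\geq1\}})\), which has two horizontal sheets.

\emph{Sliding.} In a direct sum of presentations, a horizontal summand can be translated vertically past the other summands. If its speed is non-zero while the fronts meet, the resulting Legendrian over \(M\times\R\) is embedded, because the other summands have zero slope in the \(t\) direction.

Fix \(N\geq5\) and put \(E_0=R^{Nr}\). Let \(P\) be the presentation of the constant local system \(E_0\) by a direct sum of \(N\) horizontal sheets at distinct heights. The group \(GL_{Nr}(R)\) acts on presentations of \(E_0\) by changing the isomorphism (4).

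\begin{lem}\label{split}
Let \(F\) be a presentation of \(E_0\) over \(M\).
\begin{enumerate}
\item \(F\sim C\oplus P\) for some acyclic presentation \(C\).
\item \(gF\sim F\) for every \(g\in SL_{Nr}(R)\).
\end{enumerate}
\end{lem}

\begin{proof}
(1) Place \(P\) above \(F\), and place a second copy \(P'\) above \(P\). By Lemma \ref{hom}, any map \(\alpha:E_0\oplus E_0\to E_0\) defines a sheaf
\[H_\alpha=\fib(F\oplus P\to P').\]
Creating \(N\) cusps and sliding their upper sheets upwards shows that
\[F\sim F\oplus\fib(P\to P')=H_{(0,-1)}.\]
Since \(F\) lies below \(P\), Lemma \ref{hom} shows that \((e,e')\mapsto(e,e+e')\) is induced by an automorphism of \(F\oplus P\). This automorphism is the identity on microlocalisations, as the two Legendrians are disjoint. It identifies \(H_{(0,-1)}\) with \(H_{(1,-1)}\). The latter presents the diagonal of \(E_0\oplus E_0\), which is identified with \(E_0\) by either projection.

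Now slide \(P\) below \(F\). Both stay below \(P'\), so the map to \(P'\) extends over the concordance, by Lemma \ref{hom} over \(M\times\R\). In the new position, \((e,e')\mapsto(e-e',e')\) is induced by an automorphism of \(F\oplus P\). It identifies \(H_{(1,-1)}\) with
\[H_{(1,0)}=\fib(F\to P')\oplus P,\]
compatibly with the second projection. Take \(C=\fib(F\to P')\).

(2) By (1), \(gF\sim C\oplus gP\), so it suffices to show that \(gP\sim P\). As \(R\) is a field or \(\Z\), the group \(SL_{Nr}(R)\) is generated by matrices that differ from the identity in a single off-diagonal \(r\times r\) block. Such a matrix involves two sheets of \(P\). If they are in the correct order, then by Lemma \ref{hom} it is induced by an automorphism of \(P\) which is the identity on microlocalisations, so \(gP\cong P\). If they are not, slide one past the other, apply this isomorphism, and slide it back.
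\end{proof}

If \(M\) is stably framed of dimension \(n\), then so is \(\Lambda_F\). In that case we write \([\Lambda_F]\in\pi_n^s(BG_+)\) for its bordism class.

\begin{lem}\label{euclid}
Let \(C\) be an acyclic presentation over a closed stably framed \(n\)-manifold \(M\), with \(n\geq1\). Then there is a compactly supported acyclic presentation over \(\R^n\) whose Legendrian has class \([\Lambda_C]\in\pi_n^s(BG_+)\).
\end{lem}

\begin{proof}
We may assume that \(M\) is connected. Choose a small ball over which the front consists of disjoint graphs. Pulling back along a map that collapses a smaller ball, we may assume that over this smaller ball \(C\) is pulled back from an acyclic presentation \(D\) over a point.

Let \(T_s\) denote vertical translation by \(s\). Convolve \(D\), in the \(z\) direction, with the cusp sheaf of rank one. The result is a presentation over \(\R_t\) whose front is a union of distinct vertical translates of a cusp. It is empty for \(t<0\). For \(t>0\) it is the fibre of the natural map \(T_{-s}D\to T_sD\), where \(s=t^{3/2}\). For large \(s\) this map is zero by Lemma \ref{hom}, because \(D_+=0\). Hence \(D\oplus D'\) is concordant to the empty presentation, where \(D'=T_{2s}D[-1]\).

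Add to \(C\) the pullback of \(D'\) to \(M\), with \(s\) large. This changes \([\Lambda_C]\) by \([M]\) times the signed number of sheets of \(D'\). That number is zero, since \(D'_+\) has Euler characteristic zero. Now insert the concordance from \(D\oplus D'\) to the empty presentation radially in the ball. This does not change the bordism class, and the new presentation has compact support in \(M^\circ=M\setminus\{\mathrm{pt}\}\).

The manifold \(M^\circ\) is open and has homotopy dimension less than \(n\). So its stable framing comes from a framing, and by the \(h\)-principle for open manifolds \cite{EM} it is induced by an immersion \(i:M^\circ\to\R^n\). After a small Legendrian isotopy in \(J^1M^\circ\), the image of our Legendrian in \(J^1\R^n\) is embedded. Since \(i\) is a local diffeomorphism, pushing the sheaf forward by \((i\times\mathrm{id})_!\) gives the required presentation.
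\end{proof}

\subsection{A bordism theory}

Let \(A\) be a space with a local system \(E\) with fibre \(E_0\). For a space \(Y\) over \(A\), let \(\mathcal P_n(Y)\) be the bordism group of triples consisting of a closed stably framed \(n\)-manifold \(M\), a map \(M\to Y\), and a presentation of the pullback of \(E\) to \(M\). Presentations over bordisms are required to be products in a collar of the boundary. Relative groups are defined in the same way, using manifolds with boundary.

\begin{lem}\label{homology}
The groups \(\mathcal P_*\) form a homology theory on pairs of spaces over \(A\). If \(A\) is acyclic, then \(\mathcal P_*(\mathrm{pt})\to\mathcal P_*(A)\) is an isomorphism.
\end{lem}

\begin{proof}
The usual verification of the axioms for bordism \cite[Chapter I]{CF} uses products with an interval, gluing along collars, straightening corners, and cutting along two-sided hypersurfaces. The first three apply directly to presentations that are products near the boundary.

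For cutting, let \(H\subset M\) be a two-sided hypersurface. After a small Legendrian isotopy, \(p\) is transverse to \(H\), and the induced Legendrian in \(J^1H\) is embedded. The sheaf follows the isotopy by Theorem \ref{facts}(3). Both conditions are open, so they hold on every slice of a thin collar of \(H\). We may therefore pull back along any reparametrisation of the collar coordinate. Choosing one that is constant near \(H\) gives a concordant presentation which is a product near \(H\). No change is needed where the presentation was already such a product. This proves the first claim.

The skeletal filtration now gives an Atiyah-Hirzebruch spectral sequence
\[H_i(A;\mathcal P_j(\mathrm{pt}))\Rightarrow\mathcal P_{i+j}(A),\]
in which \(\pi_1A\) acts on the coefficients through the monodromy of \(E\). If \(A\) is acyclic, then \(\pi_1A\) is perfect, so this monodromy lies in \(SL_{Nr}(R)\). By Lemma \ref{split}(2) the action is trivial. So the spectral sequence is concentrated in the column \(i=0\), where it equals \(\mathcal P_*(\mathrm{pt})\).
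\end{proof}

\begin{prop}\label{kernel}
Let \(n\geq1\), and let \(x\in\pi_n^s(BG_+)\) satisfy \(u(x)=0\) in \(K_n(R)\). Then \(x\) is the class of a compactly supported acyclic presentation over \(\R^n\).
\end{prop}

\begin{proof}
By Section \ref{plus}, for large \(N\) we can represent \(x\) by a map \(S^n\to B\Gamma_N^+\) that becomes null-homotopic in \(BGL_{Nr}(R)^+\). Let \(Y\) be the homotopy pullback of \(B\Gamma_N\to B\Gamma_N^+\) along this map. Then \(Y\to S^n\) has acyclic fibre, so it induces an isomorphism on framed bordism. Choose a closed stably framed \(n\)-manifold \(M\to Y\) whose class maps to the standard fundamental class of \(S^n\).

The map \(M\to B\Gamma_N\) defines an \(N\)-fold covering \(p:\widetilde M\to M\) with a \(G\)-bundle on \(\widetilde M\). This covering, minus the trivial one, is the pullback of \(x\) to \(h(M)\). Evaluating on the fundamental class of \(M\) gives
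\begin{equation}\label{class}
[\widetilde M]-N[M]=x\in\pi_n^s(BG_+),
\end{equation}
where \(M\) carries the trivial \(G\)-bundle.

The local system \(p_*\cL\) is classified by a map \(M\to BGL_{Nr}(R)\) that becomes null-homotopic in the plus construction. So this map lifts to the homotopy fibre \(A\) of \(BGL_{Nr}(R)\to BGL_{Nr}(R)^+\), which is acyclic. Let \(E\) be the tautological local system on \(A\). The sheaf \eqref{cover} is a presentation of \(p_*\cL\), and so defines an element of \(\mathcal P_n(A)\).

By Lemma \ref{homology}, this element is also represented by a presentation \(F\) of the \emph{constant} local system \(E_0\), over some closed stably framed manifold \(M'\). A bordism of presentations is in particular a framed bordism of the bases and of the Legendrians. So \eqref{class} gives \([\Lambda_F]-N[M']=x\).

By Lemma \ref{split}(1), \(F\sim C\oplus P\) with \(C\) acyclic. Since \([\Lambda_P]=N[M']\), we have \([\Lambda_C]=x\). Now apply Lemma \ref{euclid}.
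\end{proof}

\subsection{Surgery}

The next lemma is Dimitroglou Rizell's ambient surgery \cite{DR}, with the formal data tracked as in \cite{EGL}.

\begin{lem}\label{handles}
Let \(\Lambda_0\subset\R^{2n+1}\) be a closed Legendrian. Let \(W\) be obtained from \(\Lambda_0\times[0,1]\) by attaching handles of index at most \(n-1\). Suppose that the tautological trivialisation along \(\Lambda_0\) is extended to a trivialisation of \(TW\otimes\C\). Then \(W\) embeds as an exact Lagrangian cobordism with negative end \(\Lambda_0\), inducing this trivialisation up to homotopy relative to \(\Lambda_0\).
\end{lem}

\begin{proof}
It suffices to treat a single handle, of index \(j\). For \(j=0\), add a small unknot with its disk filling.

For \(j\geq1\), let \(S\subset\Lambda_0\) be the framed attaching sphere. The construction of \cite{DR} needs an embedded isotropic \(j\)-disk bounded by \(S\), with interior disjoint from \(\Lambda_0\), and a Lagrangian frame of its symplectic normal bundle. Along \(S\), the tangent spaces of the disk and the frame are prescribed by the framing of \(S\). Together they give a map \(S^{j-1}\to U(n)\). The given trivialisation of \(TW\otimes\C\) over the handle is a null-homotopy of this map in \(U\), and hence in \(U(n)\).

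The first \(j\) columns of the null-homotopy form a formal isotropic disk. It is a formal embedding, because the Stiefel manifold of \(j\)-frames in \(\R^{2n+1}\) is \(j\)-connected. Since \(j<n\), the \(h\)-principle for subcritical isotropic embeddings \cite[Chapter 12]{EM} realises it by an embedded isotropic disk. Generically, the interior of this disk misses \(\Lambda_0\). The remaining \(n-j\) columns, carried along the homotopy, give the Lagrangian frame. Along its core, the resulting Lagrangian handle is stably spanned by the tangent space of the disk and this frame. So it induces the given trivialisation.
\end{proof}

\begin{proof}[Proof that \textup{(2)} implies \textup{(1)} in Theorem \ref{main}]
Take \(G=\pi_1\Lambda\), with \(\rho\) the monodromy of \(\cL\). By Proposition \ref{kernel}, there is a compactly supported acyclic presentation \(F\) over \(\R^n\) whose Legendrian \(\Lambda_0\) is joined to \(\Lambda\) by a stably framed bordism \(W\to BG\). We may assume that \(W\) is connected.

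Choose a handle decomposition of \(W\) starting from \(\Lambda\), with no \(0\)-handles. Since \(\pi_1\Lambda=G\), we can slide the feet of the \(1\)-handles so that each one forms a boundary summand \(S^1\times D^n\) whose core is trivial in \(G\). Perform surgery on these cores. The \(G\)-bundle extends, and so does the stable framing for one of the two normal framings of each core. Each \(1\)-handle is thereby replaced by an \((n-1)\)-handle, and \(n-1\geq2\).

Turning the decomposition upside down, \(W\) is built from \(\Lambda_0\) by handles of index at most \(n-1\). Apply Lemma \ref{handles} to the complexification of the stable framing of \(W\). We obtain an exact Lagrangian cobordism from \(\Lambda_0\) to a Legendrian embedding of \(\Lambda\). The homotopy in that lemma frames the cobordism, extending the framing of \(\Lambda_0\) and inducing the given stable framing on \(\Lambda\).

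By Theorem \ref{facts}(1), the local system associated with \(W\to BG\) is a microsheaf on the cobordism that extends \(\mu(F)\). By Theorem \ref{facts}(4), its restriction \(\cL\) to \(\Lambda\) is the microlocal monodromy of a compactly supported sheaf.
\end{proof}

\section{Spheres and fillings}\label{applications}

Let \(n=4k-1\). Comparing the tautological trivialisation of \(TS^n\otimes\C\) with the standard stable framing defines \(\rot\in\pi_n(U)=\Z\). It is additive under connected sum. By Bott periodicity, the map \(\Z=\pi_n(O)\to\pi_n(U)\) is multiplication by \(a_k\). So a Legendrian sphere can be framed exactly when \(\rot=a_kb\) for an integer \(b\), and its framed bordism class is then \(\pm J(b)\in\pi_n^s\).

We need three classical facts; see also \cite[Sections VI.1 and VI.2]{Wei}.
\begin{enumerate}
\item[(a)] The image of \(J\) is cyclic of order \(m_k\). Its image under the complex \(e\)-invariant has order \(m_k/a_k\) (\cite{Ada}, with the Adams conjecture).
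\item[(b)] The image of \(J\) injects into \(K_n(\Z)\) \cite{Qui2}.
\item[(c)] If \(R\) is an algebraically closed field of characteristic \(p\geq0\), then \(\pi_n^s\to K_n(R)\) has the same kernel as the part prime to \(p\) of the complex \(e\)-invariant \cite{Qui1,Sus}. The map \(K_n(\F_p)\to K_n(\overline{\F}_p)\) is injective \cite{Qui1}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{spheres}]
By Section \ref{augs}, we may work with compactly supported sheaves of microlocal rank one. On a framed sphere, the microlocal monodromy of such a sheaf is trivial after a shift. So by Theorem \ref{main}, the rotation number \(a_kb\) occurs over \(R\) if and only if \(J(b)\) maps to zero in \(K_n(R)\).

Over \(\Z\), this means \(m_k\mid b\), by (a) and (b). Over a field of characteristic \(p\), it implies that the part of \(m_k/a_k\) prime to \(p\) divides \(b\), by (a) and (c). Over \(\C\) and \(\F_p\), it is equivalent to this. The last condition is in turn equivalent to \(m_k(p)\mid a_kb\). This proves all the claims for rotation numbers divisible by \(a_k\). Note that \(8\mid m_k\), so every multiple of \(m_k(p)\) is divisible by \(a_k\) when \(p\neq2\).

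Now let \(k\) and \(\rot\) be odd, and suppose that the sphere has a sheaf. Take two distant copies, and join them by a \(1\)-handle using Lemma \ref{handles}. After shifting the sheaf on one copy, the microsheaf extends over the handle. By Theorem \ref{facts}(4), the rotation number \(2\rot\) occurs. Over \(\Z\), or in characteristic other than \(2\), this is impossible because \(8\mid m_k\). In characteristic \(2\), it gives \(m_k(2)\mid\rot\).

It remains to realise all multiples of \(3\) over \(\F_2\) when \(k=1\). Let \(W\) be the connected sum of \(j\) copies of \(\C P^2\), with an open ball removed. It has handles of index \(0\) and \(2\), and \(TW\otimes\C\) is trivial. By Lemma \ref{handles}, it is an exact Lagrangian filling of a Legendrian \(S^3\subset\R^7\). The rotation number is the obstruction to extending the trivialisation over the removed ball, which is \(\pm p_1=\pm3j\). Both signs occur, by reversing the orientation of the sphere. Since \(W\) is simply connected, its Maslov class vanishes. Theorem \ref{facts}(1) and (4) now give the required sheaf over \(\F_2\).
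\end{proof}

Since \(K_n(\F_q)=0\) for even \(n>0\) \cite{Qui1}, Theorem \ref{main} also shows that every closed connected stably framed manifold of even dimension at least \(4\) has a compatible Legendrian embedding with an augmentation over \(\F_q\). Its bordism class can still obstruct fillings.

\begin{proof}[Proof of Theorem \ref{nofilling}]
The group \(\pi_{10}^s\) contains an element \(\beta_1\) of order \(3\), which is represented by a stably framed homotopy sphere \(\Lambda\) \cite{KM}. Since \(K_{10}(\Z)=\Z/2\) \cite[Section VI.10]{Wei}, its image in \(K_{10}(\Z)\) vanishes. By Theorem \ref{main}, there is a framed Legendrian embedding of \(\Lambda\) in \(\R^{21}\) with a compactly supported sheaf of microlocal rank one over \(\Z\). Extending scalars gives such a sheaf over every field, and hence an augmentation.

Let \(\mathbf M\) be the Thom spectrum of the negative of the tautological bundle over the stable oriented Lagrangian Grassmannian \(U/SO\). If \(\Lambda\) bounded an orientable immersed Lagrangian, then the Gauss map of that Lagrangian would show that \(\beta_1\) maps to zero under the unit \(\pi_{10}^s\to\pi_{10}\mathbf M\).

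The tautological bundle has trivial complexification, so twice this bundle is trivial. Its stable spherical fibration is therefore trivial after localising at \(3\), and
\[\mathbf M_{(3)}\simeq\bigl(\Sigma^\infty(U/SO)_+\bigr)_{(3)}.\]
So the unit is injective on \(3\)-torsion, which is a contradiction.
\end{proof}

\begin{thebibliography}{NRSSZ}

\bibitem[AK]{AK} M. Abouzaid and T. Kragh, \emph{On the immersion classes of nearby Lagrangians}, J. Topol. 9 (2016).

\bibitem[Ada]{Ada} J. F. Adams, \emph{On the groups \(J(X)\), IV}, Topology 5 (1966).

\bibitem[AI]{AI} D. \'Alvarez-Gavela and K. Igusa, \emph{A Legendrian Turaev torsion via generating families}, J. \'Ec. polytech. Math. 8 (2021).

\bibitem[AE]{AE} J. Asplund and T. Ekholm, \emph{Chekanov-Eliashberg dg-algebras for singular Legendrians}, J. Symplectic Geom. 20 (2022).

\bibitem[Bei]{Bei} A. Beilinson, \emph{Topological \(\mathcal E\)-factors}, Pure Appl. Math. Q. 3 (2007).

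\bibitem[CF]{CF} P. E. Conner and E. E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem[DR]{DR} G. Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. 14 (2016).

\bibitem[DWW]{DWW} W. Dwyer, M. Weiss and B. Williams, \emph{A parametrized index theorem for the algebraic \(K\)-theory Euler class}, Acta Math. 190 (2003).

\bibitem[EES]{EES} T. Ekholm, J. Etnyre and J. Sabloff, \emph{A duality exact sequence for Legendrian contact homology}, Duke Math. J. 150 (2009).

\bibitem[EL]{EL} T. Ekholm and Y. Lekili, \emph{Duality between Lagrangian and Legendrian invariants}, Geom. Topol. 27 (2023).

\bibitem[EGL]{EGL} Y. Eliashberg, S. Ganatra and O. Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020).

\bibitem[EG]{EG} Y. Eliashberg and M. Gromov, \emph{Lagrangian intersection theory: finite-dimensional approach}, Amer. Math. Soc. Transl. Ser. 2, 186 (1998).

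\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the \(h\)-principle}, Amer. Math. Soc., 2002.

\bibitem[GPS]{GPS} S. Ganatra, J. Pardon and V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).

\bibitem[Gui]{Gui} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).

\bibitem[GKS]{GKS} S. Guillermou, M. Kashiwara and P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).

\bibitem[Igu]{Igu} K. Igusa, \emph{Higher Franz-Reidemeister torsion}, Amer. Math. Soc., 2002.

\bibitem[IK]{IK} K. Igusa and J. Klein, \emph{The Borel regulator map on pictures, II}, \(K\)-Theory 7 (1993).

\bibitem[Jin]{Jin} X. Jin, \emph{Microlocal sheaf categories and the \(J\)-homomorphism}, arXiv:2004.14270.

\bibitem[JT]{JT} X. Jin and D. Treumann, \emph{Brane structures in microlocal sheaf theory}, J. Topol. 17 (2024).

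\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KM]{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres, I}, Ann. of Math. 77 (1963).

\bibitem[Lev]{Lev} C. Leverson, \emph{Augmentations and rulings of Legendrian knots}, J. Symplectic Geom. 14 (2016).

\bibitem[Li]{Li} W. Li, \emph{Lagrangian cobordism functor in microlocal sheaf theory II}, arXiv:2308.05089.

\bibitem[Liu]{Liu} H. Liu, \emph{Augmentation categories in higher dimensions}, arXiv preprint, August 2025.

\bibitem[NS]{NS} D. Nadler and V. Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

\bibitem[NRSSZ]{NRSSZ} L. Ng, D. Rutherford, V. Shende, S. Sivek and E. Zaslow, \emph{Augmentations are sheaves}, Geom. Topol. 24 (2020).

\bibitem[PR]{PR} Y. Pan and D. Rutherford, \emph{Augmentations and immersed Lagrangian fillings}, J. Topol. 16 (2023).

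\bibitem[Qui1]{Qui1} D. Quillen, \emph{On the cohomology and \(K\)-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972).

\bibitem[Qui2]{Qui2} D. Quillen, \emph{Letter from Quillen to Milnor on \(\mathrm{Im}(\pi_iO\to\pi_i^s\to K_i\Z)\)}, Lecture Notes in Math. 551, Springer, 1976.

\bibitem[Sab]{Sab} J. Sabloff, \emph{Augmentations and rulings of Legendrian knots}, Int. Math. Res. Not. (2005).

\bibitem[Seg]{Seg} G. Segal, \emph{Categories and cohomology theories}, Topology 13 (1974).

\bibitem[Sus]{Sus} A. Suslin, \emph{On the \(K\)-theory of algebraically closed fields}, Invent. Math. 73 (1983); \emph{On the \(K\)-theory of local fields}, J. Pure Appl. Algebra 34 (1984).

\bibitem[Wei]{Wei} C. Weibel, \emph{The \(K\)-book}, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
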